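# Comparison of the Guo–Jacquet trace formulas. Non-invariant transfer and singular terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chaudouard and Li have constructed a trace formula for the variety of involutions of a central simple algebra. We carry out the comparison for which it was designed, for linear and twisted linear periods on every inner form of $GL(2n)$. If two test functions have matching regular weighted orbital integrals, then all the geometric terms of their trace formulas agree, including the singular ones. No support or cuspidality hypothesis is imposed. At a finite place every test function has such a match, and matching commutes with the Bernstein center. Identities of relative characters follow. The main tool is a general approximation theorem: on the automorphic spectrum, the Bernstein center at one place can be approximated by Hecke operators at the other places.

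## 1. Introduction

### 1.1. Two symmetric spaces and their trace formulas

**1.1.1.** Let $F$ be a number field with adele ring $\mathbb A$. Let $d\in F^\times$ and $E=F[t]/(t^2-d)$, with $d=1$ if $E$ is split. Let $\eta$ be the character attached to $E$.

Let $B$ be a central simple $F$-algebra of degree $2n$, and suppose that the variety
$$X=\{x\in B\mid x^2=d,\ \operatorname{Trd}x=0\}$$
has a rational point $\theta$. Put $G=B^\times$ and let $H=G^\theta$ be the centralizer of $\theta$, so that $X=G/H$. Periods over $H$ are called linear if $d=1$, and twisted linear otherwise.

We write $X^*,G^*,H^*$ for the objects attached to $M_{2n}(F)$ and $\theta^*=\operatorname{diag}(1_n,-1_n)$. The letter $\kappa$ denotes the trivial character on $H$ and the character $\eta\circ\det$ on $H^*$. Both $X/\!/H$ and $X^*/\!/H^*$ are the space $\mathfrak c$ of monic polynomials of degree $n$.

**1.1.2. Trace formulas.** — Chaudouard and Li [CL] regularize the divergent integral
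$$\int_{H(F)\backslash H(\mathbb A)\cap G(\mathbb A)^1}\ \sum_{x\in X(F)}\varphi(h^{-1}xh)\,\kappa(h)\,dh$$
for $X^*$, and for $X$ when $d=1$. The case where $E$ is a field is treated in §2.4. One obtains distributions
$$J=\sum_{\mathfrak o\in\mathfrak c(F)}J_{\mathfrak o},\qquad J^*=\sum_{\mathfrak o\in\mathfrak c(F)}J^*_{\mathfrak o}.$$
In general they are not invariant. The regular terms are weighted orbital integrals, and [CL] reduces the others to nilpotent contributions of infinitesimal trace formulas. The program of Guo and Jacquet [G], recalled in [CL, §1.1], is to compare $J$ with $J^*$ and to deduce identities between relative characters.

**1.1.3. Earlier work.** — Jacquet [J] treated $n=1$. Guo [G] proved the fundamental lemma for the unit. C. Zhang [Z1, Z2] proved the $p$-adic transfer of ordinary orbital integrals. The comparisons in [FMW, XZ] use local hypotheses that remove the non-elliptic terms.

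For the full formulas, H. Li proved an infinitesimal weighted fundamental lemma [Li1] and identities between Fourier transforms of weighted orbital integrals [Li2]. To our knowledge, the existence of non-invariant transfer and the matching of singular terms have remained open. The second problem was solved for the invariant Jacquet–Rallis formula by Chaudouard and Zydor [CZ]. Matringe, Offen and Yang [MOY] obtained non-vanishing criteria for these periods without the trace formula.

### 1.2. Presentation of the results

**1.2.1.** Two local test functions *match* if their regular weighted orbital integrals agree on corresponding orbits and satisfy a vanishing condition on the other orbits. The definition (§2.3.2) is modelled on [La] and [Li1]. It implies the matching of ordinary orbital integrals.

**Theorem 1.2.1.1.** — *Let $\varphi=\otimes\varphi_v$ and $\varphi^*=\otimes\varphi_v^*$ be Schwartz functions on $X(\mathbb A)$ and $X^*(\mathbb A)$ that match at every place. Then*
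$$J_{\mathfrak o}(\varphi)=J^*_{\mathfrak o}(\varphi^*)\qquad\text{for every }\mathfrak o\in\mathfrak c(F).$$
*In particular $J(\varphi)=J^*(\varphi^*)$.*

For a finite place $v$, let $\mathfrak Z_v$ be the Bernstein center of $GL_{2n}(F_v)$. It acts on test functions on both spaces, through the Jacquet–Langlands correspondence.

**Theorem 1.2.1.2.** — *Let $v$ be a finite place.*

1. *Every $\varphi\in C_c^\infty(X(F_v))$ matches some $\varphi^*\in C_c^\infty(X^*(F_v))$.*
2. *If $\varphi$ and $\varphi^*$ match, so do $z\varphi$ and $z\varphi^*$ for every $z\in\mathfrak Z_v$.*

For a cuspidal representation $\pi$, define $J_\pi(\varphi)$ by the integral of §1.1.2, with the sum over $X(F)$ replaced by its $\pi$-component. This is the global relative character of $\pi$.

**Theorem 1.2.1.3.** — *Let $\varphi,\varphi^*$ be as in Theorem 1.2.1.1, and let $\pi^*$ be a cuspidal representation of $PGL_{2n}(\mathbb A)$. If $\pi^*$ is the Jacquet–Langlands transfer of $\pi$, then $J_\pi(\varphi)=J^*_{\pi^*}(\varphi^*)$. If $\pi^*$ is not a transfer from $G$, then $J^*_{\pi^*}(\varphi^*)=0$.*

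Local character identities and the weighted fundamental lemma for the whole Hecke algebra are deduced in §5.5.

**1.2.2. Method.** — No singular term is computed. Theorem 3.1.2.1 shows, by Voronoi summation, that an identity of trace formulas which survives the standard Hecke operators survives the whole Bernstein center. Proposition 4.1.2.1 shows that functions with regular support generate all test functions over the Bernstein center, modulo the covariance relations. Everything is thereby reduced to regular orbits.

The generation of the Bernstein center by gamma factors is an idea of Helm and Moss [HM]. Mao and Wan [MaW] use gamma factors as local operators to prove a fundamental lemma. Global multipliers are used to isolate cusp forms in [BLZZ].

**1.2.3. Limits of the results.** — At a real place where $E$ or $B$ is not split, Theorem 1.2.1.1 allows any matching pair, but we construct matches only for functions with regular support. On the spectral side, the cuspidal representations of $G^*$ are matched one by one. The remaining terms are matched only in total.

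### 1.3. The example $n=1$

Suppose that $E$ is a field. There are no weights, and there are two singular terms. On $X$ they are multiples of $\varphi(\pm\theta)$, and on $X^*$ they are sums of Tate integrals. Jacquet matches them by computing germs of orbital integrals.

Our proof instead replaces one split component of the test function by a sum $\sum z_i\psi_i$, where the $\psi_i$ vanish near the singular fibers. It then approximates each $z_i$ by Hecke operators at other places. The resulting test functions have no singular terms.

### 1.4. Organization of the article

Section 2 sets up weighted orbital integrals and the trace formula. Section 3 proves the approximation theorem, and Section 4 studies functions with regular support. The comparison is in Section 5.

## 2. Preliminaries

Unless stated otherwise, the constructions apply to both $X$ and $X^*$.

### 2.1. Regular orbits

**2.1.1.** In this subsection $F$ is any field of characteristic zero. For $x\in X$, the element $(x\theta+\theta x)/2d$ commutes with $x$ and $\theta$. Its reduced characteristic polynomial is the square of a polynomial $\mathfrak o(x)\in\mathfrak c$; see [CL, §4.1].

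Call $\mathfrak o$ *regular* if it is separable and $\mathfrak o(\pm1)\ne0$. In that case put
$$L=F[t]/(\mathfrak o)=\prod_{i\in I}L_i,\qquad n_i=[L_i:F],\qquad \gamma=\frac{t-1}{t+1}\in L^\times,$$
where the $L_i$ are fields.

If $\mathfrak o(x)=\mathfrak o$, the Cayley transform of $x\theta^{-1}$ gives
$$x=(1+\delta)\theta(1+\delta)^{-1},\qquad \delta\theta=-\theta\delta,\qquad \delta^2=\gamma .$$
Thus $\theta$ and $\delta$ generate the quaternion $L$-algebra $(d,\gamma)$. By dimension, it is the centralizer of $L$ in $B$. The Skolem–Noether theorem shows that the fiber $X_{\mathfrak o}(F)$ is non-empty exactly when
$$\epsilon(\mathfrak o)=[B\otimes L]-[(d,\gamma)]\in\operatorname{Br}(L)$$
vanishes. It is then a single $H(F)$-orbit, with stabilizer $L^\times$. The symbol $\epsilon$ always refers to the data defining $X$.

**2.1.2.** Write $B=\operatorname{End}_D(V)$ with $D$ a division algebra. A submodule of $V$ is *balanced* if it is $\theta$-stable and $\theta$ has reduced trace zero on it. Fix a decomposition $V=V_0^r$ compatible with $\theta$, with $r$ maximal. Thus $(B,\theta)=(M_r(B_0),\theta_0)$.

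For regular $x$ and $A\subset I$, the idempotents of $L$ define a balanced submodule $V_A$. We choose $x$ in its orbit so that each $V_A$ is a sum of some of the $r$ summands. On $X^*$ we always take $\delta=\left(\begin{smallmatrix}0&1\\ \gamma&0\end{smallmatrix}\right)$ with $\gamma$ block diagonal. This choice plays the role of a transfer factor.

### 2.2. Weights

**2.2.1.** A *family* on $I$ is a real function $y$ on the subsets of $I$, with $y(\emptyset)=0$. A *flag* $Q$ of $I$ is a chain $\emptyset\ne A_1\subsetneq\dots\subsetneq A_l=I$. We write $R\ge Q$ if $R$ refines $Q$, and we denote the trivial flag by $I$. Let $\Lambda^Q\subset\mathbb Z^I$ be the lattice of vectors with sum zero on each $A_j$.

If $y$ is submodular, the conditions $\sum_{i\in A}Y_i\le y(A)$, with equality for $A=I$, define a polytope. Imposing equality on the members of $Q$ defines a face. Its volume relative to $\Lambda^Q$ is a polynomial $\nu^Q(y)$; this is Arthur's weight $v_M^Q$. Let $\mathcal V_I$ be the span of the $\nu^Q$. Its elements are unchanged when an additive function is added to $y$.

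Put $\partial_A=\partial/\partial y(A)$ and $\partial_Q=\partial_{A_1}\cdots\partial_{A_{l-1}}$. Then $\partial_Q\nu^I=\nu^Q$, and $\partial_A\partial_{A'}\nu^I=0$ if $A$ and $A'$ are incomparable. By [A2, Lemma 6.3],
$$\partial_Q\nu(y+y')=\sum_{R\ge Q}u_R^Q(y')\,\partial_R\nu(y)\tag{2.2.1.1}$$
for $\nu=\nu^I$, hence by differentiation for all $\nu\in\mathcal V_I$. Here $u^Q_Q=1$, and $u_R^Q$ is a polynomial in $(y'(A))_{A\in R}$ that depends only on the block sizes of $Q$ and $R$. In particular, $\mathcal V_I$ is the span of the translates of $\nu^I$.

**2.2.2.** For a map $p:I'\to I$, put $p_*y(A)=y(p^{-1}A)$. The next lemma is Arthur's splitting and descent formula [A3, I, §7].

**Lemma 2.2.2.1.** — *Given finitely many surjections $p_v:I_v\to I$, one has*
$$\nu^I\Big(\sum_vp_{v*}y_v\Big)=\sum_{(Q_v)}\prod_v\nu^{Q_v}(y_v).$$
*The set of tuples $(Q_v)$ does not depend on the $y_v$. For each tuple, the summation map $\bigoplus_v\Lambda^{Q_v}\to\Lambda^I$ is an isomorphism.*

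**Proof.** — The polytope on the left is the image of the product of the polytopes of the $y_v$. Minimizing a generic linear form along the fibers tiles it by images of faces. These faces depend only on the normal fans, and for each of them the summation map is bijective over $\mathbb Q$.

A basis of vectors $e_i-e_j$ is therefore sent to the edges of a spanning tree on $I$. These edges form a $\mathbb Z$-basis of $\Lambda^I$. ∎

### 2.3. Weighted orbital integrals

**2.3.1.** Let the base field $k$ be local. We write $G,H,X$ for the sets of $k$-points. Fix a Haar measure on $H=GL_r(B_0^{\theta_0})$, and let $K$ be its standard maximal compact subgroup.

For a balanced $V'$, write $h=qk_0$ with $qV'=V'$ and $k_0\in K$, and put $b_{V'}(h)=-\log|\operatorname{Nrd}(q|_{V'})|$. Then
$$b_{V'}(hg)=b_{V'}(h)+b_{h^{-1}V'}(g).\tag{2.3.1.1}$$
For regular $x$, put $y_h(A)=b_{V_A}(h)$.

Let $\mathcal F$ be the space of flags of balanced submodules. It is a finite union of $H$-orbits, called *types*. The space of *flagged functions* is
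$$\widetilde{\mathcal S}=\mathcal S(X)\otimes C^\infty(\mathcal F).$$
An ordinary function $\varphi$ is identified with $\varphi\otimes c$, where $c$ is the characteristic function of the trivial flag. The group $H$ acts diagonally on $\widetilde{\mathcal S}$, and the Bernstein center acts on the first factor.

For regular $\mathfrak o$ with non-empty fiber and $\nu\in\mathcal V_I$, put
$$O_{\mathfrak o}(\varphi\otimes c;\nu)=\int_{L^\times\backslash H}\varphi(h^{-1}xh)\sum_Qc(h^{-1}V_Q)\,\partial_Q\nu(y_h)\,\kappa(h)\,dh ,$$
where $V_Q=(V_A)_{A\in Q}$. For ordinary functions these are the usual weighted orbital integrals. We use the same measure on $L^\times$ for $X$ and $X^*$.

**2.3.2. Matching.** — View $\epsilon(\mathfrak o)$ as an element of $(\mathbb Q/\mathbb Z)^I$, and let $\epsilon(A)$ be the sum of its coordinates in $A$. Two functions $\varphi,\varphi^*$, ordinary or flagged, *match* if the following hold for every regular $\mathfrak o$.

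- **(M1)** If $\epsilon(\mathfrak o)=0$, then $O_{\mathfrak o}(\varphi;\nu)=O_{\mathfrak o}(\varphi^*;\nu)$ for all $\nu\in\mathcal V_I$.
- **(M2)** If $\epsilon(A)\neq0$ for some member $A$ of $Q$, then $O_{\mathfrak o}(\varphi^*;\nu^Q)=0$.

If $E$ and $B$ are split, we identify $X$ with $X^*$ and every function matches itself.

**2.3.3. Constant terms.** — Let $P=MN_P$ be the stabilizer in $G$ of a standard balanced flag $V_\bullet$. The $M$-orbit $X_M$ of $\theta$ is a product of smaller spaces of the same kind as $X$. Since the flag is balanced, $\delta_P^{1/2}=\delta_{P^\theta}$ on $M^\theta$.

Write $g\cdot x=gxg^{-1}$. For $c$ supported on the type of $V_\bullet$, put
$$\varphi_P(m\cdot\theta)=\delta_P(m)^{1/2}\int_{N_P/N_P^\theta}\varphi(mu\cdot\theta)\,du,\qquad \rho(\varphi\otimes c)=\int_Kc(k_0^{-1}V_\bullet)\,(k_0\varphi)_P\,\kappa(k_0)\,dk_0 .$$
For regular $x\in X_M$, the map $N_P^\theta\to N_P/N_P^x$ is an isomorphism with constant Jacobian. Apply the Iwasawa decomposition. The term $Q$ of $O_{\mathfrak o}(\varphi\otimes c;\nu)$ becomes a non-zero factor times the weighted orbital integral of $\rho(\varphi\otimes c)$ on $X_M$, with weight $\partial_Q\nu$.

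**2.3.4. Covariance.** — Suppose $\kappa=1$. For $g\in H$, let $U_g$ act on the second factor of $\widetilde{\mathcal S}$ by
$$(U_gc)(R)=\sum_{Q\le R}c(Q)\,u_R^Q\big((b_{V'}(g))_{V'\in R}\big),\qquad R\in\mathcal F .$$
Let $\mathcal R\subset\widetilde{\mathcal S}$ be spanned by the kernels of $\rho$ on the various types, together with the elements $g^{-1}\varphi-U_g\varphi$ for $\varphi\in\widetilde{\mathcal S}$. By §2.3.3, (2.2.1.1) and (2.3.1.1), every $O_{\mathfrak o}(\,\cdot\,;\nu)$ vanishes on $\mathcal R$.

### 2.4. The trace formula

**2.4.1. Automorphic linear forms.** — Let $F$ be a number field and $\bar G=G/\mathbb G_m$. Let $\mathcal C(\bar G)$ be the space of smooth functions on $\bar G(\mathbb A)$ that are bi-invariant under some compact open subgroup of the finite adelic points, and whose derivatives are $O(\|g\|^{-C})$ for every $C$. At each level it is a Fréchet space. Compact support at the finite places is not required.

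Call $f\in\mathcal C(\bar G)$ *negligible* if it acts by zero on $L^2(N_P(\mathbb A)M_P(F)\backslash\bar G(\mathbb A))$ for every parabolic subgroup $P$. A linear form is *automorphic* if it is continuous at each level and vanishes on negligible functions.

Integration over $(H/\mathbb G_m)(\mathbb A)$ sends $f$ to a function $\varphi$ on $X(\mathbb A)$. The seminorms $\sup_x\|x\|^C|Y\varphi(x)|$, for $Y$ in the enveloping algebra, are continuous in $f$. Every Schwartz function arises in this way.

**2.4.2.** Global measures are products of local ones. Each $\mathfrak a_M$ has the coordinates $\log|\operatorname{Nrd}|$ of the blocks and the corresponding Lebesgue measure. The local decompositions of §2.1.2 are chosen to refine the global one.

In the notation of [A1] and [CL, §4.4], put
$$k_P(g)=\int_{[N_P]}\ \sum_{x\in X(F)\cap P}\varphi((ug)^{-1}\cdot x)\,du,$$
$$k^T(h)=\sum_P(-1)^{\dim\mathfrak a_P^G}\sum_{\xi\in P^\theta(F)\backslash H(F)}\hat\tau_P(H_P(\xi h)-T_P)\,k_P(\xi h).$$
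Here $P$ runs over the parabolic subgroups of $G$ that contain the standard minimal parabolic subgroup of $H$. The integral $J^T(\varphi)$ of $k^T\kappa$ is an exponential polynomial in $T$, and $J(\varphi)$ is its constant term. Restricting the sums to $\mathfrak o(x)=\mathfrak o$ defines $J_{\mathfrak o}$.

We also allow a function that is flagged at one finite place $w$. If $c$ has the type of an $F$-rational flag, put
$$J(\varphi\otimes c)=J^M(\rho(\varphi\otimes c)).$$
Here $\rho$ is the adelic constant term, and $J^M$ is the tensor product of the trace formulas of the factors of $X_M$, with measures compatible with the Iwasawa decomposition. For the other types put $J(\varphi\otimes c)=0$.

**Proposition 2.4.2.1.** — *These distributions are well defined and have the following properties.*

1. *For fixed $c$, the form $f\mapsto J(\varphi\otimes c)$ is automorphic.*
2. *The sum $J=\sum J_{\mathfrak o}$ converges absolutely on Schwartz functions. For a locally constant $\zeta$ on $\mathfrak c(F_w)$, one has $J_{\mathfrak o}(\zeta\varphi)=\zeta(\mathfrak o)J_{\mathfrak o}(\varphi)$.*
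3. *If $\kappa_w=1$, then $J$ vanishes when the component at $w$ lies in $\mathcal R$.*
4. *If $X_{\mathfrak o}(F)$ is empty, then $J_{\mathfrak o}=0$. If $\mathfrak o$ is regular and $x\in X_{\mathfrak o}(F)$, then*
$$J_{\mathfrak o}(\varphi\otimes c)=\prod_i\operatorname{vol}(L_i^\times\backslash\mathbb A_{L_i}^1)\int_{\mathbb A_L^\times\backslash H(\mathbb A)}\varphi(h^{-1}xh)\sum_Qc(h_w^{-1}V_Q)\,\nu^Q(y_h)\,\kappa(h)\,dh .$$

**Proof.** — We treat ordinary functions first.

*An estimate.* Let $P'\subset P$ be standard parabolic subgroups of $G$ that differ by one simple root $\alpha$. Let $g=uak_0$, where $u\in N_0(\mathbb A)$, $k_0$ lies in a fixed compact set, and $a\in A_0^\infty\cap G(\mathbb A)^1$. Suppose that the simple roots of $M_P$ are bounded below on $a$. We claim that for every $t>0$,
$$|k_P(g)-k_{P'}(g)|\le p_t(f)\,\alpha(a)^{-t}\|a\|^C,\tag{2.4.2.1}$$
with $p_t$ a continuous seminorm and $C$ independent of $t$.

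The function $k_P$ and its derivatives are $O(\|g\|^C)$ for a fixed $C$. Hence the difference between $k_P$ and its constant term along $P'$ satisfies this bound [MW1, Lemma I.2.10].

That constant term differs from $k_{P'}$ by the contribution of the rational points $x\in P\setminus P'$. In the block of $x$ that would vanish for $x\in P'$, choose a non-zero entry farthest from the diagonal. Conjugation by upper unipotent matrices does not change it. Conjugation by $a^{-1}$ multiplies it by a positive root of $M_P$ that involves $\alpha$. By the product formula, these terms have $\|(u'g)^{-1}\cdot x\|\gg\alpha(a)^\varepsilon$ for some $\varepsilon>0$, uniformly in $u'\in N_{P'}(\mathbb A)$. The decay of $\varphi$ now gives (2.4.2.1).

*Convergence and assertion 1.* Use the partition of [CL, §2.3] if $d=1$, and that of [A1, Lemma 6.4] for $H$ otherwise. It writes $k^T$ as a sum of translates of the functions
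$$F^{P_1}(\cdot,T)\,\sigma_1^2\sum_{P_1\subset P\subset P_2}\pm k_P .$$
Let $P_1\ne P_2$. On the support of such a term, $\alpha(a)\ge e^{\langle\alpha,T\rangle}$ for $\alpha\in\Delta_0^2\setminus\Delta_0^1$. Moreover $\|a\|$ is bounded by a power of $e^{\|T\|}\max_\alpha\alpha(a)$ [A1, Corollary 6.2]. Pair the groups $P$ using a root that attains this maximum. By (2.4.2.1), the function $k^T-F^G(\cdot,T)k_G$ decreases rapidly in $h$, continuously in $f$. It also decreases rapidly in $T$ away from the walls.

Thus $J^T$ is continuous. It vanishes for negligible $f$, because each $P(F)$-orbit in $X(F)\cap P$ contributes an integral of the kernel of $f$ on $N_P(\mathbb A)M_P(F)\backslash\bar G(\mathbb A)$.

For $d=1$, the functions $T\mapsto J^T(\varphi)$ lie in a fixed finite-dimensional space of exponential polynomials [CL, §3.5]. If $E$ is a field, the groups $P$ correspond bijectively to the standard parabolic subgroups of $H$, and all are balanced. Since $\delta_P^{1/2}=\delta_{P^\theta}$, the computation of [A2, §2] applies and shows that $J^T$ is a polynomial of bounded degree. In both cases $J$ is a fixed linear combination of finitely many $J^T$. This proves 1.

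*Assertion 2.* Note that $\mathfrak o(u\cdot x)=\mathfrak o(x)$ for $x\in P$ and $u\in N_P$. The assertion then follows from continuity by cutting $\varphi$ near the rational points of $\mathfrak c$, as in [CL, §4.2].

*Assertion 3.* For $d=1$ this is the covariance formula of [CL, §3.5], where it is also shown that only balanced flags contribute. If $E$ is a field, expand $\hat\tau_P(H_P(\xi hg)-T)$ by means of the functions $\Gamma_Q$, as in [A2, §3]. The modulus characters cancel, and the integral of $\Gamma_Q$ over $\mathfrak a_Q^G$ is the polynomial $u_Q^I$.

*Assertion 4.* For $d=1$ this is [CL, §4.6]. Let $E$ be a field. By continuity we may suppose that $\varphi$ has compact support. The polynomial $J_{\mathfrak o}^T$ is asymptotic to
$$\int_{L^\times\backslash H(\mathbb A)^1}F^G(h,T)\,\varphi(h^{-1}xh)\,dh .$$
Let $T$ be large and $\varphi(h^{-1}xh)\neq0$. By the lower bound proved above, the parabolic subgroup attached to $h$ by the partition contains $x$. It is therefore the stabilizer of some $V_Q$.

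So $F^G(h,T)=1$ exactly when $\hat\tau_P(H_P(h)-T_P)=0$ for the stabilizers $P$ of all proper non-zero $V_A$. Integration over the stabilizer of $x$ gives the volume factor times $\nu^I(y_h+y_T)$, with $y_T$ linear in $T$. Two asymptotic polynomials are equal, and we set $T=0$.

*Flagged functions.* The constant term is continuous and preserves negligibility. So 1, 2 and 4 follow from the same assertions for $X_M$, using §2.3.3 and the product formula.

For 3, write $k_0g\in N_P^\theta\,m(k_0)K$ at $w$. A change of variables gives
$$\rho\big(g^{-1}(\varphi\otimes c)\big)=\int_Kc(k_0^{-1}V_\bullet)\;m(k_0)^{-1}(k_0\varphi)_P\,dk_0 .$$
Apply the covariance formula for $X_M$ under the integral. ∎

## 3. Approximation of the Bernstein center

### 3.1. Statement

**3.1.1.** Let $B_1,\dots,B_s$ be central simple $F$-algebras of the same degree $N$, possibly with repetitions. Put $\bar G_j=B_j^\times/\mathbb G_m$ and $\mathcal C=\bigoplus_j\mathcal C(\bar G_j)$.

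The Bernstein center $\mathfrak Z_v$ of $GL_N(F_v)$ maps onto that of each inner form [Co], and so acts on $\mathcal C$. Let $\mathsf T(\mathfrak n)$ be the Hecke operator of the integral matrices whose determinant generates the ideal $\mathfrak n$.

Let $I_P(\sigma)$ be a representation of some $\bar G_j(\mathbb A)$ induced from a unitary cuspidal representation. By [BR] it has an isobaric transfer $\Pi$ to $GL_N$. This transfer is compatible with the action of $\mathfrak Z_v$ and with the archimedean standard gamma factors. Pseudo-Eisenstein series are dense, so a function that kills every $I_P(\sigma)$ is negligible.

**3.1.2.** Let $\ell$ be an automorphic linear form on $\mathcal C$. Let $\mathcal K$ be the space of $f\in\mathcal C$ such that
$$\ell(\mathsf T(\mathfrak n)f)=0\quad\text{for all }\mathfrak n\text{ prime to some finite set }S.$$
It is understood that $S$ contains the archimedean places, and that $f$ and the $B_j$ are unramified outside $S$. Taking $\mathfrak n=1$ shows that $\ell$ vanishes on $\mathcal K$.

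**Theorem 3.1.2.1.** —

1. *The space $\mathcal K$ is stable under $\mathfrak Z_v$ for every finite place $v$.*
2. *Let $f\in\mathcal K$, and let $\Pi_0$ be a cuspidal representation of $PGL_N(\mathbb A)$. There is $f'\in\mathcal C$ with $\ell(f')=0$ that acts as $f$ on the representations with transfer $\Pi_0$, and by zero on all other $I_P(\sigma)$.*

### 3.2. Local transforms

Fix an additive character $\psi$ of $\mathbb A/F$ with archimedean components $\exp(2\pi i\operatorname{tr}_{F_v/\mathbb R})$. Fix a cuspidal representation $\tau$ of $GL_m(\mathbb A)$. For $W\in C_c^\infty(F_v^\times)$, define a function $W^\sharp$, which depends on $\Pi_v$, by
$$\int W^\sharp(x)\,\omega(x)^{-1}d^\times x=\gamma(\tfrac12,\Pi_v\times\tau_v\omega,\psi_v)\int W(x)\,\omega(x)\,d^\times x\qquad(\operatorname{Re}\omega\ll0).$$
We shall realize the scalars $W^\sharp(x)$ by operators on $\mathcal C$.

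**3.2.1. Finite places.** — A given $f$ involves only a finite union $\Omega_v$ of Bernstein components. On one component, the semisimple parameters are $\bigoplus_i\sigma_i\otimes\operatorname{unr}(z_i)$. The $\sigma_i$ are irreducible, and we choose them equal whenever they are unramified twists of each other.

Let $\sigma$ be an irreducible parameter with $e$ unramified self-twists. Normalize the $\sigma_i$ in its twist class to equal $\sigma$, and put $Y=q^s$. The gamma factor at $\frac12+s$ of the tensor product with $\sigma^\vee$ is
$$c\prod_i(Y/z_i)^{k_i}\prod_{\sigma_i=\sigma}\frac{1-(q^{1/2}Y/z_i)^e}{1-(q^{-1/2}Y/z_i)^e}.\tag{3.2.1.1}$$
The constant $c\ne0$ and the integers $k_i$ depend only on the component. For the contragredient tensor product, one replaces $z_i$ by $z_i^{-1}$ and changes $c$.

It follows that $W^\sharp(x)$ is given on $\Omega_v$ by an element of $\mathfrak Z_v$, which is zero for large $|x|$. The Laurent coefficients of (3.2.1.1) satisfy a linear recurrence over $\mathfrak Z_v$. So at a fixed level these operators grow at most polynomially in $|x|^{-1}$. Every Laurent coefficient of $\gamma(\frac12+s,\Pi_v\times\tau_v,\psi_v)$ is of the form $W^\sharp(1)$.

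**Lemma 3.2.1.1.** — *As $\sigma$ varies, the Laurent coefficients of (3.2.1.1) and of its contragredient generate the algebra of regular functions on $\Omega_v$. For $\sigma=1$, the coefficients of (3.2.1.1) generate the spherical Hecke algebra of $PGL_N(F_v)$.*

**Proof.** — Let $\mathcal A$ be the algebra generated, and fix $\sigma$. Multiply the lowest coefficients of the two series. The product is locally constant, and it is non-zero exactly where $\sum k_i$ is minimal. So $\mathcal A$ contains the idempotent of that locus, and the two lowest coefficients are invertible in $\mathcal A$ there. Repeat on the complement.

We may therefore divide both series by their leading terms. Taking logarithms shows that $\mathcal A$ contains $\sum_{\sigma_i=\sigma}z_i^{ej}$ for all $j\ne0$.

Next multiply the $a$-th elementary symmetric functions of the $z_i^e$ and of the $z_i^{-e}$. The product is $1$ where $\sigma$ has multiplicity $a$, and $0$ where the multiplicity is smaller. Descending induction on $a$ gives the idempotent of each multiplicity, hence of each component. On a component, the power sums generate the coordinate ring.

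For the last assertion, take logarithms and use $\prod z_i=1$. ∎

We also use Deligne's stability theorem [De, Lemme 4.16]. If $\omega$ is sufficiently ramified, then $\gamma(\frac12+s,\Pi_v\times\tau_v\omega,\psi_v)$ is a monomial in $Y$, the same for all $\Pi_v\in\Omega_v$ with trivial central character. The function
$$\phi_j=(q\,1_{1+\mathfrak p^{j+1}}-1_{1+\mathfrak p^j})/(q-1)$$
involves only characters of conductor $j+1$. So for large $j$ there is a $W$, involving only such characters, with $W^\sharp=\phi_j$ for all these $\Pi_v$. Note that $|\phi_j|\le1$, that $\phi_j(1)=1$, and that $\phi_j(x)\to0$ for $x\neq1$.

**3.2.2. Archimedean places.** —

**Lemma 3.2.2.1.** — *For $W\in C_c^\infty(F_\infty^\times)$, the scalars $W^\sharp(x)$ are realized by continuous operators on $\mathcal C$ that commute with convolution. Moreover:*

1. *$W^\sharp(a)f$ decreases rapidly in every seminorm as $a\to\infty$ in a fractional ideal of $F$;*
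2. *there are functions $W_t$ such that $W_t^\sharp(1)f\to f$ for every $f\in\mathcal C$.*

**Proof.** — Fix $v\mid\infty$ and one of the algebras $B_v$. Let $dg$ be its self-dual measure and $d^\times g=|\operatorname{Nrd}g|^{-N}dg$. Put $e=(-1)^{N/2}$ if $B_v$ is not split, and $e=1$ otherwise. Let $\mathsf L$ be left translation. For $\beta\in C_c^\infty(F_v^\times)$ and $t\ge1$, consider the oscillatory integral
$$\Gamma_t(\beta)f=e\,t^{\dim_{\mathbb R}B_v/2}\int_{B_v^\times}\psi_v\big(t\operatorname{Trd}(g-1)\big)\,|\operatorname{Nrd}g|^{N/2-2\pi it}\,\beta(\operatorname{Nrd}g)\,\mathsf L(g)^{-1}f\;d^\times g .$$

The derivative of the phase along $g\mapsto\exp(Y)g$ is $2\pi t\operatorname{tr}_{F_v/\mathbb R}\operatorname{Trd}(Y(g-1))$. Away from $g=1$, each integration by parts gains a factor $t^{-1}(1+|g|)^{-1}$, where $|g|$ is a Euclidean norm. The derivatives that reach $f$ act on it before $\mathsf L(g)^{-1}$, so they do not worsen its growth in $g$. This defines the integral independently of cutoffs, and shows that it commutes with translations.

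At $g=1$ the Hessian is the trace form. For $F_v=\mathbb R$, its signature is $N$ in the split case and $-N$ otherwise, and the sign $e$ compensates for the difference. Stationary phase gives
$$\Gamma_t(\beta)f\longrightarrow c\,\beta(1)f\qquad(t\to\infty),\tag{3.2.2.1}$$
with $c\neq0$ depending only on $F_v$ and $N$.

On the support of $\beta(\operatorname{Nrd}g/y)$, the size of $g^{-1}$ is polynomially bounded in $|g|$ and $|y|^{-1}$, and $|g|\gg|y|^\varepsilon$. Hence, for each seminorm $p$, there is $C$ such that
$$p\big(\Gamma_t(\beta(\cdot/y))f\big)\le|y|^{-C'}p'(f)\qquad\text{for every }C'\ge C.\tag{3.2.2.2}$$
The seminorm $p'$ depends on $C'$. The bound is uniform in $t\geq1$ and for $\beta$ in bounded sets.

Put $\Gamma(\beta)=\Gamma_1(|\cdot|^{2\pi i}\beta)$. The local functional equation of [GJ], applied to functions in $C_c^\infty(B_v^\times)$, says that $\Gamma(W(\cdot/x))$ realizes $W^\sharp(x)$ when $\tau$ is the trivial character.

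In general, $\tau_\infty$ is a subquotient of a principal series with characters $\chi_1,\dots,\chi_m$, and gamma factors are multiplicative. Define $W^\sharp(x)$ by applying the tensor product of the $\Gamma$, over $v\mid\infty$ and $1\le i\le m$, to
$$(a_1,\dots,a_m)\longmapsto W(a_1\cdots a_m/x)\prod_i\chi_i(a_i)^{-1}.$$
To do so, cut this function into dyadic pieces $|a_{i,v}|\asymp y_{i,v}$. On each piece, apply first the operator with the largest $y_{i,v}$, say $y_{\max}$. By (3.2.2.2), we gain an arbitrary power of $y_{\max}$ and lose a fixed power of the other $y_{i,v}^{\pm1}$.

If $\prod_v|x|_v$ is bounded below, all the $y_{i,v}^{\pm1}$ and $|x|_v$ are bounded by powers of $y_{\max}$. This proves convergence and assertion 1.

For assertion 2, take $W(a)=W_0(t^{-Nm}a)|a|^{-2\pi it}$ with $W_0(1)=1$. Substitute $g\mapsto tg$ in each integral; the center acts trivially. Up to a non-zero scalar independent of the algebra, $W^\sharp(1)$ becomes the tensor product of the $\Gamma_t$ applied to $W_0(a_1\cdots a_m)\prod\chi_i(a_i)^{-1}$. Conclude by (3.2.2.1), (3.2.2.2) and dominated convergence. ∎

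### 3.3. Proof of Theorem 3.1.2.1

**3.3.1. Voronoi summation.** — Let $f\in\mathcal K$. Enlarge $S$ so that $\tau$ and $\psi$ are unramified outside $S$ and the ring $\mathcal O_S$ is principal. Define Hecke operators $\lambda(\mathfrak n)$ by
$$\sum_{\mathfrak n}\lambda(\mathfrak n)\,\mathrm N\mathfrak n^{-s}=L^S(\tfrac12+s,\Pi\times\tau),$$
and define $\lambda^\vee(\mathfrak n)$ in the same way from the contragredients. Their norms on $\mathcal C$ grow polynomially in $\mathrm N\mathfrak n$. If $\tau$ is the trivial character, then $\lambda(\mathfrak n)=\mathrm N\mathfrak n^{-N/2}\mathsf T(\mathfrak n)$.

For $W=\otimes_{v\in S}W_v$, put
$$f_W=\sum_{a\in\mathcal O_S\setminus0}W(a)\,\lambda(a)f-\sum_{a\in\mathcal O_S\setminus0}\lambda^\vee(a)\,W^\sharp(a)f .\tag{3.3.1.1}$$
The first sum is finite. The second runs over a fractional ideal, and converges absolutely in $\mathcal C$ by §3.2.

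On $I_P(\sigma)$, the action of $f_W$ is a scalar multiple of that of $f$. To find the scalar, consider the functions $\sum\lambda(a)W(ax)$ and $\sum\lambda^\vee(a)W^\sharp(a/x)$ on $F_S^\times/\mathcal O_S^\times$. Their Mellin transforms converge in opposite half-planes. By the global functional equation, both equal
$$L^S(\tfrac12,\Pi\times\tau\omega)\,\widehat W(\omega),\qquad \widehat W(\omega)=\int W(x)\,\omega(x)\,d^\times x .\tag{3.3.1.2}$$
These $L$-functions have polynomial growth in vertical strips away from their poles, by [GS] and the Phragmén–Lindelöf principle. A pole occurs only if a cuspidal constituent of $\Pi$ is $(\tau\omega)^\vee$ up to a power of the norm [MW2, Appendice].

Apply Mellin inversion separately for each character of the compact part of $F_S^\times/\mathcal O_S^\times$. Up to a normalization of measure, the scalar is the sum of the residues of (3.3.1.2).

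**3.3.2. Isolating the term $a=1$.** — Assume that $\ell(\lambda(\mathfrak n)f)=0$ for all $\mathfrak n$ prime to $S$. Let $v$ be a finite place, and enlarge $S$ to contain $v$ and at least one other finite place. Choose $W_v$ and $W_\infty$ freely. At the other finite places of $S$, choose $W$ so that $W^\sharp=\phi_j$.

For large $j$, the characters in the support of $\widehat W$ are too ramified for (3.3.1.2) to have a pole on any representation where $f$ acts non-trivially. So $f_W$ is negligible, and $\ell(f_W)=0$. By assumption, $\ell$ kills the first sum of (3.3.1.1), hence also the second. Let $j\to\infty$. Dominated convergence leaves only $a=1$:
$$\ell\big(W_\infty^\sharp(1)\,W_v^\sharp(1)f\big)=0 .\tag{3.3.2.1}$$
Lemma 3.2.2.1(2) then gives $\ell(W_v^\sharp(1)f)=0$.

**3.3.3. Assertion 1.** — Take first for $\tau$ the trivial character. The assumption of §3.3.2 holds for every $f\in\mathcal K$. Since $\mathsf T$ is multiplicative on coprime ideals, $\mathsf T(\mathfrak n)f\in\mathcal K$ for $\mathfrak n$ prime to $S$. Applying §3.3.2 to these functions shows that $W_v^\sharp(1)f\in\mathcal K$.

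By the last assertion of Lemma 3.2.1.1, $\mathcal K$ is therefore stable under all spherical Hecke operators at unramified places. The assumption of §3.3.2 now holds for every $\tau$. It also holds after replacing $\Pi$ by its contragredient, which amounts to passing to the opposite algebras.

Up to an unramified twist, every supercuspidal representation of $GL_m(F_v)$ is a component of some cuspidal $\tau$ [He, Appendice 1]. So $\mathcal K$ is stable under all the coefficients in Lemma 3.2.1.1, hence under $\mathfrak Z_v$.

**3.3.4. Assertion 2.** — By assertion 1 and (3.3.2.1), applied to translates of $W_\infty$, the form $\ell$ kills every term of (3.3.1.1). Thus $\ell(f_W)=0$ for all $\tau$ and all $W\in C_c^\infty(F_S^\times)$.

Take $\tau=\Pi_0^\vee$. A pole of (3.3.1.2) can only occur at $\omega=\omega_0|\cdot|^{\pm1/2}$, where $\Pi\otimes\omega_0=\Pi_0$. Then $\omega_0^N=1$, and there are finitely many such characters unramified outside $S$.

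Choose $W$ so that $\widehat W$ vanishes at all these points except $|\cdot|^{1/2}$. The scalar of §3.3.1 is non-zero exactly when $\Pi=\Pi_0$. A multiple of $f_W$ is the required $f'$. ∎

## 4. Functions with regular support

In this section $k$ is a local field of characteristic zero. Let $\widetilde{\mathcal S}_{\rm rs}$ be the space of flagged functions with compact support in the regular locus.

### 4.1. Generation under the Bernstein center

**4.1.1.** Let $k$ be $p$-adic and $\kappa=1$. Let $M$ be as in §2.3.3.

**Proposition 4.1.1.1.** — *Let $\xi$ be an $M^\theta$-invariant distribution on $X_M$ that is finite under the Bernstein center of $M$. If $\xi$ vanishes on an invariant dense open subset, then $\xi=0$.*

**Proof.** — By [AGS, Theorem A], the wave front set of $\xi$ consists of nilpotent covectors.

Suppose $\xi\neq0$. Its support is closed and invariant, so it contains points $x$ for which $s=x\theta^{-1}$ is semisimple. Choose one for which the centralizer $\mathfrak m_s$ has minimal dimension. Decompose $\mathfrak m_s=\mathfrak h_s\oplus\mathfrak p_s$ under $\theta$. Write $\mathfrak p_s=\mathfrak z\oplus\mathfrak p'$, where $\mathfrak z$ is central and $\mathfrak p'$ lies in the derived algebra.

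The map $(h,Y)\mapsto h\cdot(\exp(Y)x)$ is submersive for $Y$ in an invariant neighborhood of $0$ in $\mathfrak p_s$. Pulling back gives an invariant distribution $\xi_x$ on that neighborhood. Its wave front set at $0$ is nilpotent, and $0$ lies in its support. By minimality, its support is contained in $\mathfrak z\times\mathcal N$, where $\mathcal N$ is the nilpotent cone of $\mathfrak p'$.

If $\mathfrak p'=0$, then $\xi_x$ is a non-zero constant function near $0$. This contradicts the vanishing on a dense open set.

Suppose $\mathfrak p'\ne0$. The space $\mathcal D$ of invariant distributions on $\mathcal N$ is finite-dimensional, since $\mathcal N$ has finitely many orbits. Consider the distributions $\xi_x(\beta\otimes\cdot)$, with $\beta$ supported in a neighborhood of $0$ in $\mathfrak z$. As the neighborhood shrinks, they form a decreasing family of non-zero subspaces of $\mathcal D$. Take $\mu\neq0$ in the intersection.

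Let $\phi$ be supported near a non-nilpotent point of $\mathfrak p'$. The wave front condition gives $\hat\mu(\phi(\varpi^j\cdot))=0$ for all large $j$. Dilation acts invertibly on the finite-dimensional space $\mathcal D$, so this holds for every $j$. Hence both $\mu$ and $\hat\mu$ are supported on $\mathcal N$.

By the homogeneity argument of Jacquet and Rallis, in the form of [AG, §7.3], such a distribution is zero provided that
$$\operatorname{tr}\big(\operatorname{ad}\mathsf h\mid(\mathfrak h_s)_{\mathsf e}\big)<\dim\mathfrak p'$$
for every $\mathsf e\in\mathcal N$. Here $\mathsf h$ is the neutral element of a graded $\mathfrak{sl}_2$-triple through $\mathsf e$.

This inequality can be checked over $\bar k$, factor by factor. In each block of $M$, both $\theta$ and $x$ have trace zero, so $\theta$ has trace zero on the eigenspaces $s=1$ and $s=-1$. The factors are therefore $(\mathfrak{gl}_a\oplus\mathfrak{gl}_a,\mathfrak{gl}_a)$ and $(\mathfrak{gl}_{2a},\mathfrak{gl}_a\oplus\mathfrak{gl}_a)$. For the first kind, the trace is the dimension of a nilpotent orbit, which is less than $a^2-1$ when $a>1$. For the second kind, the inequality is proved in [JR, §3]; see also [AG, §7.7]. Thus $\mu=0$, a contradiction. ∎

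**4.1.2.** Let $\mathfrak Z$ be the Bernstein center of $GL_{2n}(k)$.

**Proposition 4.1.2.1.** — *One has $\widetilde{\mathcal S}=\mathfrak Z\,\widetilde{\mathcal S}_{\rm rs}+\mathcal R$.*

**Proof.** — Let $X_M'\subset X_M$ be the dense open set of points that are regular in $X$. We first show that the image of $\mathcal S(X'_M)$ generates the coinvariants $\mathcal S(X_M)_{M^\theta}$ over $\mathfrak Z$.

On each Bernstein component, these coinvariants are finitely generated over the center of $M$ [AGS, §4], hence over $\mathfrak Z$. A non-zero quotient by $\mathfrak Z\,\mathcal S(X_M')$ would therefore have a non-zero $\mathfrak Z$-eigenfunctional. That functional is finite under the center of $M$, which contradicts Proposition 4.1.1.1.

Now use descending induction on the length of the type. The map $\rho$ is $\mathfrak Z$-linear, because $\varphi\mapsto\varphi_P$ factors through the normalized Jacquet module. The $P$-orbit of $\theta$ is closed. Taking $c$ concentrated near $V_\bullet$, we see that $\rho$ is onto $\mathcal S(X_M)$ and that it maps regular functions onto $\mathcal S(X'_M)$.

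For such $c$ and for $g\in M^\theta$, one has $\rho(g(\varphi\otimes c))=g\rho(\varphi\otimes c)$. Finally, $U_g$ is the identity modulo longer types. So, modulo $\mathcal R$ and longer types, the functions of the given type form a quotient of $\mathcal S(X_M)_{M^\theta}$. The first part completes the induction. ∎

### 4.2. Transfer of regular functions

Here $k$ may be archimedean. The base change analogue of the next lemma is in [La].

**Lemma 4.2.1.** — *Let $\mathfrak o$ be regular with non-empty fiber. Every linear form on $\mathcal V_I$ is $O_{\mathfrak o}(\varphi;\cdot)$ for an ordinary function $\varphi$ with compact regular support. Every element of $\widetilde{\mathcal S}_{\rm rs}$ on $X$ matches an ordinary function on $X^*$ with compact regular support.*

**Proof.** — For the first assertion, it suffices to show that an element $\nu\in\mathcal V_I$ vanishing on all the $y_h$ is zero.

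Choosing one summand $V_0$ in each $V_{\{i\}}$ gives a subgroup $GL_I(k)\subset H$. On it, $y_h(A)$ is a fixed positive multiple of $\log\|\bigwedge_{i\in A}h^{-1}e_i\|$. Given scalars with $|\lambda_i|\geq1$, let $i_0$ maximize $|\lambda_i|$. Define $h$ by
$$h^{-1}e_{i_0}=\lambda_{i_0}e_{i_0},\qquad h^{-1}e_i=e_i+\lambda_ie_{i_0}\quad(i\ne i_0).$$
The logarithm above is then $\max_{i\in A}\log|\lambda_i|+O(1)$.

Suppose $\nu\neq0$, and let $\nu_0\in\mathcal V_I$ be its top homogeneous part, of degree $l$. Then $\nu_0$ vanishes on all families $y(A)=\max_{i\in A}s_i$ with $s_i\ge0$.

Fix a flag $A_1\subsetneq\dots\subsetneq A_{l+1}=I$, and put $A_0=\emptyset$. Take $s_i=t_a$ on $A_a\setminus A_{a-1}$, with $0<t_1<\dots<t_{l+1}$. The coefficient of $t_1\cdots t_l$ in $\nu_0(y)$ is
$$\sum\partial_{A_1'}\cdots\partial_{A'_l}\nu_0,\qquad A'_a\subset A_a,\quad A'_a\not\subset A_{a-1}.$$
Only chains contribute. Induction on $\sum|A_a|$ shows that $\partial_Q\nu_0=0$ for every flag with $l+1$ members. Formula (2.2.1.1) at $y=0$ gives $\nu_0=0$, a contradiction.

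For the second assertion, use a partition of unity on the regular set of $\mathfrak c(k)$. Over a small open set $\mathcal U$, the algebra $L$ and the class $\epsilon$ are constant, and $X^*$ is the product $\mathcal U\times L^\times\backslash H^*$. Choose functions on $L^\times\backslash H^*$ that give a basis of $\mathcal V_I^*$. In this basis, the orbital integrals of the given function have coordinates in $C_c^\infty(\mathcal U)$. The corresponding sum of products satisfies (M1). It is supported where $\epsilon=0$, so it also satisfies (M2). ∎

## 5. Comparison

### 5.1. The standard Hecke operators

Call a finite place $v$ *good* if $2d$ is a unit, $B_v$ is split, and the compact subgroups are the stabilizers of a $\theta$-stable lattice $\Lambda_0$, with volume one. Let $\varphi_k(x)$ be the number of $x$-stable sublattices of colength $k$ in $\Lambda_0$, and define $\varphi^*_k$ in the same way. Thus $\varphi_0$ is the basic function and $\varphi_k=\mathsf T(\mathfrak p^k)\varphi_0$.

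**Proposition 5.1.1.** — *At a good place, $\varphi_k$ and $\varphi_k^*$ match.*

**Proof.** — We may suppose that $v$ is inert. We follow the reduction to base change in [G] and [Li1].

Let $\phi$ be a spherical function on $GL_n(E_v)$, with base change $\mathrm{bc}(\phi)$. Write the antilinear map $\delta$ as $\delta_0\sigma$, where $\sigma$ is Galois conjugation. Labesse's non-invariant fundamental lemma [La] states that, for $\nu\in\mathcal V_I$,
$$\int_{L^\times\backslash GL_n(E_v)}\phi(h^{-1}\delta_0\sigma(h))\,\nu(y_h)\,dh=\int_{L^\times\backslash GL_n(F_v)}\mathrm{bc}(\phi)(h^{-1}\gamma h)\,\nu(y_{(h,h)})\,dh .\tag{5.1.1}$$

Let $t_a$ and $t_a^E$ be the characteristic functions of the integral $n\times n$ matrices, over $F_v$ and $E_v$ respectively, whose determinant has valuation $a$. They are zero unless $a\in\mathbb N$. Write $t^\vee(g)=t(g^{-1})$, and put
$$e=v(\det(1-\gamma)),\qquad r=v(\det\gamma),\qquad \phi=t^E_{(k-e+r)/2}*t^{E\vee}_{(k-e)/2}.$$

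*The space $X$.* For $\mathcal O_{E_v}$-lattices, $(1+\delta)\Lambda'\subset\Lambda$ is equivalent to $\Lambda\supset\delta\Lambda'\subset\delta\Lambda$. Counting colengths shows that $O_{\mathfrak o}(\varphi_k;\nu)$ is the left side of (5.1.1).

*The space $X^*$.* The inclusion $(1+\delta)(\Lambda_3\oplus\Lambda_4)\subset\Lambda_1\oplus\Lambda_2$ is equivalent to
$$\Lambda_1\supset\Lambda_4\subset\Lambda_2\supset\gamma\Lambda_3\subset\gamma\Lambda_1 .$$
The successive colengths satisfy $a_2+a_4=k-e$ and $a_1+a_3=k-e+r$, and the sign $\kappa$ is $(-1)^{a_1+a_2}$. The Satake transform gives
$$\sum(-1)^{a_1+a_2}\,t_{a_1}*t^\vee_{a_2}*t_{a_3}*t^\vee_{a_4}=\mathrm{bc}(\phi).$$
So $O_{\mathfrak o}(\varphi^*_k;\nu)$ is the right side of (5.1.1), provided that $y_{(h_1,h_2)}$ may be replaced by $y_{(h_1,h_1)}$ in every integral
$$\int\phi_1(h_1^{-1}h_2)\,\phi_2(h_2^{-1}\gamma h_1)\,\nu^Q(y_{(h_1,h_2)})\,dh_1dh_2$$
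with $\phi_1,\phi_2$ spherical.

Expand the weight around $y_{(h_1,h_1)}$ by (2.2.1.1). Let $M\subset GL_n$ be the Levi subgroup of a flag $R\ge Q$. By the Iwasawa decomposition, the term $R$ is a Weyl discriminant factor times
$$\int_{L^\times\backslash M}\int_M\phi_{1,M}(m')\,\phi_{2,M}(m'^{-1}m^{-1}\gamma m)\,u_R^Q(y_{(1,m')})\,\nu^R(y_{(m,m)})\,dm'dm .$$
Only the factor $u_R^Q$ depends on the order of the blocks. The family $y_{(1,m')}$ is additive on the blocks of $M$, so the sum of this factor over the orders is the volume of a point. It vanishes unless $R=Q$. This proves (M1).

For (M2), note that $\epsilon(A)=\frac12v(\det\gamma_A)$ modulo $\mathbb Z$. The right side of (5.1.1) with $\nu=\nu^Q$ is an integral of a constant term of $\mathrm{bc}(\phi)$. That constant term is supported where every block has a determinant of even valuation. ∎

### 5.2. Regular terms

**Proposition 5.2.1.** — *Let $\varphi$ and $\varphi^*$ be factorizable, matching at every place, and possibly flagged at one finite place. Then $J_{\mathfrak o}(\varphi)=J_{\mathfrak o}^*(\varphi^*)$ for every regular $\mathfrak o$.*

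**Proof.** — Let $I_v$ be the set of places of $L$ above $v$, with its projection $p_v:I_v\to I$. Up to an additive function, $y_h=\sum_vp_{v*}y_{h_v}$. At almost every place, $O_{\mathfrak o}(\varphi_v;\nu)=\nu(0)$ and $\epsilon_v=0$.

Apply Proposition 2.4.2.1(4) and Lemma 2.2.2.1 over a large finite set of places. When the fiber has a rational point, the term is a common volume factor times
$$\sum_{(Q_v)}\prod_vO_{\mathfrak o}(\varphi_v;\nu^{Q_v}).$$
This includes the flagged case, because $\partial_{Q_w}$ kills $\nu^I(\sum p_{v*}y_v)$ unless $Q_w$ is the inverse image of a flag of $I$.

If all $\epsilon_v$ vanish, then $\epsilon(\mathfrak o)=0$ by the Brauer–Hasse–Noether theorem. The result then follows from (M1).

Otherwise $J_{\mathfrak o}(\varphi)=0$, and we adapt Arthur's vanishing argument [A3, II, §8]. Suppose that a tuple $(Q_v)$ contributes to $J^*_{\mathfrak o}(\varphi^*)$. By (M2), $\epsilon_v\in\Lambda^{Q_v}\otimes\mathbb Q/\mathbb Z$ for every $v$. By reciprocity in each field $L_i$, the element $(\epsilon_v)$ maps to zero in $\Lambda^I\otimes\mathbb Q/\mathbb Z$. This map is injective by Lemma 2.2.2.1. So all $\epsilon_v$ vanish, a contradiction. ∎

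**Corollary 5.2.2.** — *Suppose in addition that both functions have regular support at some finite place. Then $J(z\varphi)=J^*(z\varphi^*)$ for every finite $v$ and every $z\in\mathfrak Z_v$.*

**Proof.** — Let $\mathfrak n$ be prime to a large finite set. Then $\mathsf T(\mathfrak n)\varphi$ and $\mathsf T(\mathfrak n)\varphi^*$ match by Proposition 5.1.1, and they have only regular terms. Their trace formulas agree by Proposition 5.2.1.

Write the flagged components as finite sums $\sum\varphi_a\otimes c_a$, and lift the functions to the groups. Use one copy of the group for each $c_a$. By Proposition 2.4.2.1(1), $\ell=J-J^*$ is an automorphic linear form. Apply Theorem 3.1.2.1(1). ∎

### 5.3. Singular terms: proof of Theorem 1.2.1.1

Choose a good split place $w$ at which both functions are basic. For $\psi\in\widetilde{\mathcal S}$ at $w$, put
$$\Delta(\psi)=J(\psi\otimes\varphi^w)-J^*(\psi\otimes\varphi^{*w}).$$
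The form $\Delta$ vanishes on $\mathcal R$ by Proposition 2.4.2.1(3). It vanishes on $\mathfrak Z_w\widetilde{\mathcal S}_{\rm rs}$ by Corollary 5.2.2. So $\Delta=0$ by Proposition 4.1.2.1.

Take $\psi=\zeta\varphi_w$, where $\zeta$ is the characteristic function of a compact open neighborhood of $\mathfrak o$ in $\mathfrak c(F_w)$. Then
$$\sum_{\mathfrak o'}\zeta(\mathfrak o')\big(J_{\mathfrak o'}(\varphi)-J^*_{\mathfrak o'}(\varphi^*)\big)=0 .$$
The series converges absolutely. Shrinking the neighborhood gives $J_{\mathfrak o}(\varphi)=J^*_{\mathfrak o}(\varphi^*)$. ∎

### 5.4. Non-invariant transfer: proof of Theorem 1.2.1.2

Let $k$ be $p$-adic. We first prove assertion 2, allowing $\varphi$ to be flagged while $\varphi^*$ is ordinary.

**5.4.1. Condition (M1).** — Choose a number field $F$ with $F_v=k$. Choose a global $d$ in the given square class, with $d=1$ if that class is trivial. Let $v'$ be another finite place with the same decomposition in $E$. The Brauer class with invariants $\operatorname{inv}B_0$ at $v$, its opposite at $v'$, and zero elsewhere globalizes $(B_0,\theta_0)$. This globalizes $(B,\theta)$ with the same $r$.

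Fix a regular point of $X(k)$. Approximate its element $\delta$ by a rational one with the same blocks. We obtain a rational regular $\mathfrak o$ with $I_v=I$. Orbital integrals are locally constant in $\mathfrak o$, so it suffices to show that the linear form
$$\mu=O_{\mathfrak o}(z\varphi;\cdot)-O_{\mathfrak o}(z\varphi^*;\cdot)$$
on $\mathcal V_I$ is zero.

Fix a good split place $w\neq v$. At each place other than $v$ and $w$, choose a compactly supported matching pair whose orbital integral at $\mathfrak o$ is $\nu\mapsto\nu(0)$. The basic functions serve almost everywhere, and Lemma 4.2.1 supplies the rest.

At $w$, choose a function with regular support whose orbital integral at $\mathfrak o$ is evaluation at a prescribed family $y_w$. Only finitely many rational invariants meet the supports of the resulting global functions, before or after applying $z$. Shrink the support at $w$ so that only $\mathfrak o$ remains.

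Corollary 5.2.2 and Proposition 2.4.2.1(4) now give
$$\mu\big(\nu^I(\,\cdot+p_{w*}y_w)\big)=0 .$$
The family $p_{w*}y_w$ is arbitrary, and the translates of $\nu^I$ span $\mathcal V_I$. Hence $\mu=0$.

**5.4.2. Null functions.** — Call a function on $X^*(k)$ *null* if all its regular weighted orbital integrals vanish. A global function with a null component has no regular terms. The argument of §5.4.1, with $\ell=J^*$ and with $X$ omitted, shows that null functions are stable under the Bernstein center.

The same holds on a product of two such spaces. Indeed, the null functions there form the space $\mathcal N_1\otimes\mathcal S_2+\mathcal S_1\otimes\mathcal N_2$, where $\mathcal N_i\subset\mathcal S_i$ are the null functions on the factors.

**5.4.3. Condition (M2).** — Let $A\subset I$ have size $n_1=\sum_{i\in A}n_i$. Then
$$\epsilon(A)=n_1\operatorname{inv}B-\operatorname{inv}(d,\det\gamma_A)$$
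depends only on $n_1$ and on the sign $\eta(\det\gamma_A)$.

Let $\psi=\rho(\varphi^*\otimes1)$ be the constant term of type $(n_1,n-n_1)$; if $n_1=n$, take $\psi=\varphi^*$. By §2.3.3, the integrals $O_{\mathfrak o}(\varphi^*;\nu^Q)$ with $A\in Q$ are, up to non-zero factors, the weighted orbital integrals of $\psi$. So (M2) says the following: for certain pairs $(n_1,s)$, the weighted orbital integrals of $\psi$ vanish where the first block has $\eta(\det\gamma)=s$.

On the first factor, consider
$$\iota(x)=-w_0xw_0^{-1},\qquad w_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The map $\iota$ commutes with the Bernstein center. It replaces $\delta$ by its conjugate under $\operatorname{diag}(\gamma,1)$. It therefore multiplies all weighted orbital integrals by $\eta(\det\gamma)$.

The condition for $(n_1,s)$ thus says that $\psi+s\,\psi\circ\iota$ is null. By §5.4.2 it is stable under $\mathfrak Z$. This proves assertion 2.

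**5.4.4. Existence.** — Consider the flagged functions on $X$ that match an ordinary function on $X^*$. We have just shown that they form a $\mathfrak Z$-module. This module contains $\widetilde{\mathcal S}_{\rm rs}$ by Lemma 4.2.1. It contains $\mathcal R$, whose elements match zero. By Proposition 4.1.2.1 it is all of $\widetilde{\mathcal S}$. ∎

### 5.5. Relative characters

**Proof of Theorem 1.2.1.3.** — Lift $(\varphi,\varphi^*)$ to $f\in\mathcal C(\bar G)\oplus\mathcal C(\bar G^*)$, and take $\ell=J-J^*$. Theorem 1.2.1.1 and Proposition 5.1.1 show that $f\in\mathcal K$.

Let $f'$ be given by Theorem 3.1.2.1(2) for $\Pi_0=\pi^*$. Its kernels for proper parabolic subgroups vanish. Its kernel on $G^*$ is the $\pi^*$-component of the kernel of $f$. Its kernel on $G$ is the $\pi$-component, or zero if there is no $\pi$. The identity $\ell(f')=0$ is the assertion. ∎

**Corollary 5.5.1.** — *Suppose that $E$ and $B$ are split at the archimedean places. Let $\pi$ be an $H$-distinguished cuspidal representation of $\bar G(\mathbb A)$ with cuspidal transfer $\pi^*$. At every finite place $v$ there are non-zero relative characters $\Theta_{\pi_v}$ and $\Theta_{\pi_v^*}$ such that*
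$$\Theta_{\pi_v}(\varphi_v)=\Theta_{\pi^*_v}(\varphi^*_v)$$
*for all matching pairs.*

**Proof.** — Choose a factorizable $\varphi$ with $J_\pi(\varphi)\neq0$. It has a match by Theorem 1.2.1.2(1) and Proposition 5.1.1. Fix the components outside $v$ in Theorem 1.2.1.3. ∎

In particular $J^*_{\pi^*}\ne0$. Under this archimedean hypothesis, one recovers by the trace formula the direct implication of the Guo–Jacquet conjecture, which is proved in general in [MOY].

**Corollary 5.5.2.** — *At a good place, $h\varphi_0$ and $h\varphi_0^*$ match for every $h$ in the spherical Hecke algebra.*

**Proof.** — The center $\mathfrak Z_v$ maps onto the spherical Hecke algebra. Apply Theorem 1.2.1.2(2) to Proposition 5.1.1. ∎

## References

- [A1] J. Arthur, *A trace formula for reductive groups I*, Duke Math. J. 45 (1978).
- [A2] J. Arthur, *The trace formula in invariant form*, Ann. of Math. 114 (1981).
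- [A3] J. Arthur, *The invariant trace formula I, II*, J. Amer. Math. Soc. 1 (1988).
- [AG] A. Aizenbud, D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009).
- [AGS] A. Aizenbud, D. Gourevitch, E. Sayag, *$\mathfrak z$-finite distributions on $p$-adic groups*, Adv. Math. 285 (2015).
- [BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, *Isolation of the cuspidal spectrum, with application to the Gan–Gross–Prasad conjecture*, Ann. of Math. 194 (2021).
- [BR] A. I. Badulescu, D. Renard, *Unitary dual of $GL(n)$ at archimedean places and global Jacquet–Langlands correspondence*, Compos. Math. 146 (2010).
- [CL] P.-H. Chaudouard, H. Li, *Une formule des traces pour les espaces symétriques. Le cas de Guo-Jacquet*, arXiv:2602.06617.
- [Co] J. Cohen, *Transfer of representations and orbital integrals for inner forms of $GL_n$*, Canad. J. Math. 70 (2018).
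- [CZ] P.-H. Chaudouard, M. Zydor, *Le transfert singulier pour la formule des traces de Jacquet–Rallis*, Compos. Math. 157 (2021).
- [De] P. Deligne, *Les constantes des équations fonctionnelles des fonctions $L$*, in Lecture Notes in Math. 349 (1973).
- [FMW] B. Feigon, K. Martin, D. Whitehouse, *Periods and nonvanishing of central $L$-values for $GL(2n)$*, Israel J. Math. 225 (2018).
- [G] J. Guo, *On a generalization of a result of Waldspurger*, Canad. J. Math. 48 (1996).
- [GJ] R. Godement, H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260 (1972).
- [GS] S. Gelbart, F. Shahidi, *Boundedness of automorphic $L$-functions in vertical strips*, J. Amer. Math. Soc. 14 (2001).
- [He] G. Henniart, *La conjecture de Langlands locale pour $GL(3)$*, Mém. Soc. Math. France 11–12 (1984).
- [HM] D. Helm, G. Moss, *Converse theorems and the local Langlands correspondence in families*, Invent. Math. 214 (2018).
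- [J] H. Jacquet, *Sur un résultat de Waldspurger*, Ann. Sci. École Norm. Sup. 19 (1986).
- [JR] H. Jacquet, S. Rallis, *Uniqueness of linear periods*, Compos. Math. 102 (1996).
- [La] J.-P. Labesse, *Noninvariant base change identities*, Mém. Soc. Math. France 61 (1995).
- [Li1] H. Li, *An infinitesimal variant of Guo-Jacquet trace formula II*, arXiv:2001.07083.
- [Li2] H. Li, *On certain identities between Fourier transforms of weighted orbital integrals on infinitesimal symmetric spaces of Guo-Jacquet*, arXiv:2410.23648.
- [MaW] Z. Mao, C. Wan, *The unit and spherical Hecke fundamental lemmas for the Friedberg–Jacquet comparison*, arXiv:2611.39863.
- [MOY] N. Matringe, O. Offen, C. Yang, *Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations*, arXiv:2509.00441.
- [MW1] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press (1995).
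- [MW2] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. École Norm. Sup. 22 (1989).
- [XZ] H. Xue, W. Zhang, *Twisted linear periods and a new relative trace formula*, Peking Math. J.
- [Z1] C. Zhang, *On the smooth transfer for Guo–Jacquet relative trace formulae*, Compos. Math. 151 (2015).
- [Z2] C. Zhang, *On linear periods*, Math. Z. 279 (2015).
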